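\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbf T}
\newcommand{\s}{\mathcal S}
\newcommand{\jt}{\mathsf{Jt}}
\newcommand{\ba}{\mathbf a}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathscr C}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Ker}{\operatorname{Ker}}
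\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rev}{\operatorname{rev}}

\begin{document}
\title{The classification of constant Jordan types in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine which Jordan types are constant Jordan types, in every rank, when the characteristic is zero or exceeds the number of Jordan blocks.

We first prove that a Jordan type is shared by all non-zero linear combinations of some $r$ commuting nilpotent operators if and only if every block size below the largest one occurs at least $r-1$ times. Each such type is realized by slicing an interval persistence module over $\ZZ^2$.

We next consider an elementary abelian $p$-group of rank $r$, and classify the stable constant Jordan types with fewer than $\max\{p,2r-2\}$ blocks. We also prove the conjecture of Carlson, Friedlander, and Pevtsova that, for $p\geq 5$, the stable type $[2][1]^j$ occurs only if $j\geq r-1$.
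\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Multiparameter persistence modules have no barcode, so they are studied through invariants that can be computed without decomposing them. Chindris, Kang, and Kline \cite{CKK} introduced such an invariant, the Jordan type $\jt_\s(M)$ of a persistence module $M$ at a sequence of slices $\s$. It records the Jordan blocks of the sum of the structure maps between consecutive slices. As they note, other linear combinations of these maps could be used instead.

When the slices are equally spaced antidiagonals of $\ZZ^d$, the translation-invariant combinations form a linear space of commuting nilpotent operators. The modules for which the choice of a non-zero combination does not matter are modules of constant Jordan type, in the sense of the theory of Carlson, Friedlander, and Pevtsova \cite{CFP} that motivated \cite{CKK}. A basic problem of that theory, raised in \cite{CFP} and studied at length in \cite{Ben17}, is to decide which Jordan types occur. Our goal is to solve this problem for any number of operators, in characteristic zero and in characteristic larger than the number of blocks.

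Let us fix the notation needed for our main results. Throughout, $K$ is an algebraically closed field of characteristic $p\geq 0$, and $V$ is a $K$-vector space of dimension $r\geq 2$. A \emph{$V$-module} is a finite-dimensional $\Sym(V)$-module on which $V$ acts by nilpotent operators. It has \textbf{\emph{constant Jordan type}} $\ba=(a_1,\ldots,a_n)\in\NN^n$ if every non-zero $e\in V$ acts with exactly $a_j$ Jordan blocks of size $j$ for all $j$, where $a_j:=0$ for $j>n$. We also write $\ba=[n]^{a_n}\cdots[1]^{a_1}$, and we set
\begin{equation}
|\ba|:=\sum_j a_j \qquad\text{and}\qquad b_j:=\sum_{i>j}a_i .
\end{equation}
We call $\ba$ \textbf{\emph{$m$-admissible}} if $a_j\geq m$ for every $j\geq1$ with $b_j>0$. In other words, every block size below the largest one occurs at least $m$ times.

Let $\s_m$ be the sequence of $n$ antidiagonals of $\ZZ^2$ at spacing $m$. The restriction of a persistence module to $\s_m$ is a $V$-module with $\dim V=m+1$; see Section \ref{basics-sec}.

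\begin{theorem}\label{main-thm}
Let $\ba\in\NN^n$ be non-zero, and assume that $p=0$ or $|\ba|<p$. The following statements are equivalent:
\begin{enumerate}[(a)]
\item there is a $V$-module of constant Jordan type $\ba$;
\item $\ba$ is $(r-1)$-admissible;
\item there is an interval module over $\ZZ^2$ of constant Jordan type $\ba$ at $\s_{r-1}$.
\end{enumerate}
\end{theorem}

Thus, in characteristic zero, the largest dimension of a commutative space of matrices whose non-zero members all lie in the non-zero nilpotent orbit of type $\ba$ is exactly
$$
1+\min\{a_j\mid b_j>0\}.
$$
A space of $u\times v$ matrices of constant rank $s>0$ gives a module of type $[2]^s[1]^{u+v-2s}$. For these modules, we recover Westwick's bound $r\leq u+v-2s+1$ from \cite{Wes}.

We next turn to the original setting of \cite{CFP}. Let $p>0$, and let $E$ be an elementary abelian $p$-group of rank $r$. The $KE$-modules are the $V$-modules killed by $e^p$ for all $e\in V$. The \emph{stable} Jordan type $(a_1,\ldots,a_{p-1})$ is obtained by forgetting the blocks of size $p$, whose number is unrestricted. We write $\rev(\ba):=(a_{p-1},\ldots,a_1)$.

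\begin{theorem}\label{stable-thm}
Let $\ba\in\NN^{p-1}$ with $|\ba|<\max\{p,2r-2\}$. Then $\ba$ is the stable Jordan type of a $KE$-module of constant Jordan type if and only if
$$
\ba=\ba'+\rev(\ba'')
$$
for some $(r-1)$-admissible $\ba',\ba''\in\NN^{p-1}$.
\end{theorem}

We point out that stable types with one block were classified by Benson \cite{Ben10}, and restrictions on those with two blocks were found by Baland \cite{Bal}. In \cite{Ben13}, Benson showed that a stable type with $\sum_j ja_j\leq\min\{r-1,p-2\}$ has only blocks of size one. That theorem gives a weak form of \cite[Conjecture 9.7]{CFP}, which is the ``only if'' part of our next result for $s=1$.

\begin{theorem}\label{cfp-thm}
Let $p\geq5$ and $s\geq 1$. There is a $KE$-module of stable constant Jordan type $[2]^s[1]^j$ if and only if $j\geq r-1$.
\end{theorem}

These three theorems rest on two obstructions, which hold for any number of blocks.

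\begin{theorem}\label{obstruction-thm}
Let $M$ be a $V$-module of constant Jordan type $\ba$.
\begin{enumerate}[(a)]
\item If $j\geq 1$ and $a_j<r-1$, then
$$
b_j(b_j+1)\cdots(b_j+a_j)=0 \quad\text{in } K.
$$
\item Let $j\geq2$ with $a_j\neq0$. Assume that each $i\in\{j-1,j,j+1\}$ with $a_i\neq0$ is non-zero in $K$. Then
$$
a_{j-1}+a_{j+1}\geq r-1 .
$$
\end{enumerate}
\end{theorem}

For $KE$-modules with $r=2$, parts (a) and (b) reduce to the statements conjectured by Rickard and by Suslin, respectively (see \cite{Ben14} and \cite[Section 9]{CFP}). The case $j=1$ of Rickard's statement was proved by Benson \cite{Ben14}. Those statements concern block sizes that are missing altogether, and they do not involve the rank. The classification requires the sharp dependence on $r$, and this is the subject of the present paper. We obtain it in (a) from traces of symmetrizers in a derived category of vector bundles, and in (b) from Artin's vanishing theorem.

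The bounds on $|\ba|$ in Theorems \ref{main-thm} and \ref{stable-thm} cannot be dropped (see Remark \ref{sharp-rmk}). In positive characteristic, we do not classify the types beyond these bounds.

\section{Persistence modules of constant Jordan type: Basic definitions}\label{basics-sec}

If a nilpotent operator $T$ has Jordan type $\ba$, then
\begin{equation}\label{rank-eqn}
b_j=\rk(T^j)-\rk(T^{j+1})\qquad\text{and}\qquad a_j=b_{j-1}-b_j .
\end{equation}

Let $M=\left((M_q),(M_{q',q})_{q\leq q'}\right)$ be a persistence module over $\ZZ^d$. All our persistence modules are pointwise finite-dimensional and have finite support. For $q\in\ZZ^d$, write $|q|:=q_1+\cdots+q_d$. Given $m,n\geq1$, consider the slices
$$
\s_m:=(S_1,\ldots,S_n),\qquad S_i:=\{q\in\ZZ^d \mid |q|=im\}.
$$
(To get finite slices as in \cite{CKK}, intersect them with any box containing the support of $M$.) Set $M|_{\s_m}:=\bigoplus_{i=1}^n\bigoplus_{q\in S_i}M_q$.

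Let $f=\sum_\nu c_\nu x^\nu\in K[x_1,\ldots,x_d]_m$ be a form of degree $m$. We define an operator $\T_M(f)$ on $M|_{\s_m}$ by
\begin{equation}
\T_M(f)(v):=\sum_\nu c_\nu M_{q+\nu,q}(v)\qquad\text{for } v\in M_q,\ q\in S_i,\ i<n,
\end{equation}
and by zero on the last slice. These operators are nilpotent, and they commute because $M$ is a functor. Hence $M|_{\s_m}$ is a $V$-module for $V=K[x_1,\ldots,x_d]_m$. When $f$ is the sum of all monomials of degree $m$, the Jordan type of $\T_M(f)$ is the invariant $\jt_{\s_m}(M)$ of \cite{CKK}.

\begin{definition}
A persistence module $M$ has \emph{constant Jordan type $\ba$ at $\s_m$} if $\T_M(f)$ has Jordan type $\ba$ for every $f\neq0$.
\end{definition}

\begin{rmk}\label{torus-rmk}
Let $m=1$ and $t\in(K^\times)^d$. Conjugation by the operator that acts on $M_q$ as the scalar $t^q$ takes $\T_M(\sum c_ix_i)$ to $\T_M(\sum t_ic_ix_i)$. Thus the Jordan type of $\T_M(\sum c_ix_i)$ depends only on which $c_i$ are non-zero.

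For $d=2$, the blocks of $\T_M(x_1)$ and $\T_M(x_2)$ are the bars of $M$ along the horizontal and the vertical lines of the strip $1\leq|q|\leq n$. So $M$ has constant Jordan type at $\s_1$ if and only if the lengths of both families of bars are given by $\jt_{\s_1}(M)$.
\end{rmk}

Now let $p>0$ and $E=\langle g_1,\ldots,g_r\rangle\simeq(\ZZ/p)^r$. If $V$ is the span of the elements $g_i-1$, then $KE=\Sym(V)/(e^p\mid e\in V)$, and our notion of constant Jordan type is the usual one (see \cite{Ben17}). Let $\Omega M$ denote the kernel of a projective cover of $M$. The following facts are well known \cite{CFP}.

\begin{lemma}\label{heller-lemma}
If $M$ and $N$ are $KE$-modules of stable constant Jordan types $\ba'$ and $\ba''$, then $M\oplus\Omega N$ has stable constant Jordan type $\ba'+\rev(\ba'')$.
\end{lemma}

\begin{proof}
For $0\neq e\in V$, the algebra $KE$ is free over $K[e]\simeq K[t]/(t^p)$. Hence restriction to $K[e]$ commutes with $\Omega$ up to free summands. Over $K[t]/(t^p)$, the operator $\Omega$ exchanges the blocks of sizes $j$ and $p-j$ for $0<j<p$. Finally, the number of blocks of size $p$ is determined by the stable type and the dimension.
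\end{proof}

\section{The realization of admissible types by interval modules}\label{realization-sec}

Recall that an \emph{interval} of $\ZZ^2$ is a non-empty, convex, and connected subposet $I$. The \emph{interval module} $K_I$ has a copy of $K$ at each point of $I$, identity maps between comparable points of $I$, and is zero elsewhere. The construction below iterates the classical example of a space of matrices of constant rank given by multiplication of polynomials (see \cite{Wes}). For $m=1$, it is closely related to the duals of the $W$-modules of \cite{CFS}.

\begin{prop}\label{realization-prop}
Let $m\geq1$, and let $\ba\in\NN^n$ be non-zero and $m$-admissible. In any characteristic, there is a finite interval $I\subseteq\ZZ^2$ such that $K_I$ has constant Jordan type $\ba$ at $\s_m$.
\end{prop}

\begin{proof}
Set $h_i:=b_{n-i}$ for $1\leq i\leq n$. Admissibility says that
\begin{equation}\label{growth-eqn}
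h_{i+1}\geq h_i+m\qquad\text{whenever } i<n \text{ and } h_i>0 .
\end{equation}
Let $D_i:=\{(u,im-u)\mid 0\leq u<h_i\}\subseteq S_i$, and define
$$
I:=\{q\in\ZZ^2\mid |q|\leq nm+1\text{ and } q\geq q'\text{ for some } q'\in D_1\cup\cdots\cup D_n\}.
$$
This set is finite and convex. A point of $S_{i+1}$ lying above a point of $D_i$ has first coordinate between $0$ and $h_i+m-1$, so it belongs to $D_{i+1}$ by $(\ref{growth-eqn})$. It follows that $I\cap S_i=D_i$ for all $i$. Every point of $I$ is comparable to a point of $D_n\neq\emptyset$, and consecutive points of $D_n$ have their join in $I$. Therefore $I$ is an interval.

Identify the part of $K_I$ on $S_i$ with the space of polynomials in $z$ of degree less than $h_i$, by sending the basis vector at $(u,im-u)$ to $z^u$. For $i<n$, the operator $\T_{K_I}(f)$ maps the $i^{th}$ slice to the next one by multiplication by $f(z,1)$. If $f\neq0$, this map is injective, and so
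$$
\rk\left(\T_{K_I}(f)^j\right)=h_1+\cdots+h_{n-j}\qquad\text{for } 0\leq j\leq n.
$$
By $(\ref{rank-eqn})$, the number of blocks of size greater than $j$ is $h_{n-j}=b_j$ for $0\leq j<n$, and there are no blocks of size greater than $n$. Thus the Jordan type is $\ba$.
\end{proof}

\begin{example}
For $m=2$ and $\ba=[3]^2[2]^5[1]^2$, the three slices have dimensions $2$, $7$, and $9$. We get a three-dimensional commutative space of $18\times18$ matrices whose non-zero members all have Jordan type $\ba$. By Theorem \ref{main-thm}, there is no such space of dimension four when $p=0$ or $p>9$.
\end{example}

\section{The trace obstruction and the necessity of admissibility}\label{trace-sec}

In this section, we prove Theorem \ref{obstruction-thm}(a). We will construct a class $\omega$ of degree two with $\omega^{r-1}\neq0$, whose action on a bundle of rank $b_j$ factors through a bundle of rank $a_j$ placed in odd degree. The obstruction comes from taking tensor powers of this factorization.

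\subsection{A tensor category of vector bundles}
Let $U:=V\setminus\{0\}$, viewed as a variety with structure sheaf $\OO$. The trivial bundle $\VV:=V\otimes\OO$ has a tautological section $\theta$, whose value at $e$ is $e$. It gives an exact sequence of vector bundles
\begin{equation}\label{euler-eqn}
0\to\OO\xrightarrow{\ \theta\ }\VV\to\QQ\to0 .
\end{equation}

A \emph{$V$-bundle} is a vector bundle on $U$ together with a linear action of $V$ by commuting $\OO$-linear endomorphisms. Morphisms of $V$-bundles commute with $V$. The action extends $\OO$-linearly to $\VV$, and $\theta$ then acts on the fiber at $e$ as $e$ does. For the $V$-bundle $M\otimes\OO$ attached to a $V$-module $M$, this is the operator $\theta$ used in \cite{FP,BP}.

Let $\CC$ be the category of $V$-bundles on which $\theta$ acts as zero. It is an exact category, with the sequences that are exact as sequences of sheaves. We let $y\in V$ act on a tensor product over $\OO$ as $y\otimes1+1\otimes y$, and on a dual bundle $F^\vee$ as minus the transpose. This makes $\CC$ a symmetric monoidal category whose unit is $\OO$ with the zero action. The evaluation $F\otimes F^\vee\to\OO$ and the coevaluation $\OO\to F\otimes F^\vee$ are morphisms in $\CC$.

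The tensor product is exact in each variable. Therefore the bounded derived category $D^b(\CC)$ (see \cite[Section 10]{Buh}) is symmetric monoidal under the tensor product of complexes, with the Koszul sign rule.

\begin{definition}
A \emph{lift} of $B\in\CC$ is a $V$-bundle $N$ with morphisms $\pi:N\to B$ and $\iota:B\to N$ such that $\pi$ is surjective, $\iota$ is injective on every fiber, and $\theta$ acts on $N$ as $\iota\pi$.
\end{definition}

For a lift, we have $\pi\iota\pi=\pi\theta=\theta\pi=0$, and so $\pi\iota=0$. The sheaves $\Ker\pi$, $\Coker\iota$, and $A:=\Ker\pi/\iota(B)$ are vector bundles killed by $\theta$. They fit into exact sequences
\begin{equation}\label{two-seq-eqn}
0\to B\xrightarrow{\ \iota\ }\Ker\pi\to A\to0
\qquad\text{and}\qquad
0\to A\to\Coker\iota\xrightarrow{\ \pi\ }B\to0
\end{equation}
in $\CC$. Composing their connecting morphisms, we obtain a morphism
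\begin{equation}\label{epsilon-eqn}
\varepsilon(N):\ B\xrightarrow{\ \delta\ }A[1]\xrightarrow{\ \delta'\ }B[2]
\end{equation}
in $D^b(\CC)$. It is a version of the cohomology operator of Eisenbud \cite{Eis} for the hypersurface $\theta=0$.

\begin{example}\label{unit-ex}
Let $N_0:=\OO\oplus\VV$, with $y\cdot(g,v):=(0,gy)$ for $y\in V$. The maps $\pi(g,v)=g$ and $\iota(g)=(0,g\theta)$ make $N_0$ a lift of $\OO$. Here $A=\QQ$. The first sequence in $(\ref{two-seq-eqn})$ is $(\ref{euler-eqn})$ with the zero action, and the second one is
\begin{equation}\label{taut-eqn}
0\to\QQ\to\OO\oplus\QQ\to\OO\to0,\qquad y\cdot(g,\bar v)=(0,g\bar y).
\end{equation}
We define $\omega:=\varepsilon(N_0):\OO\to\OO[2]$.
\end{example}

\begin{lemma}\label{lift-lemma}
For every lift $N$ of $B\in\CC$, we have $\varepsilon(N)=\pm\,\omega\otimes\id_B$.
\end{lemma}

\begin{proof}
Let $(N_1,\pi_1,\iota_1)$ and $(N_2,\pi_2,\iota_2)$ be two lifts of $B$. Let $N_3$ be the fiber product of $\pi_1$ and $\pi_2$, with its surjection $\pi_3$ onto $B$. Since $\pi_1\iota_1=0=\pi_2\iota_2$, we have a morphism $\iota_3:=(\iota_1,\iota_2):B\to N_3$, which is injective on fibers. Moreover,
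$$
\theta(v_1,v_2)=(\iota_1\pi_1v_1,\iota_2\pi_2v_2)=\iota_3\pi_3(v_1,v_2),
$$
so $N_3$ is a lift of $B$. The projections $N_3\to N_1$ and $N_3\to N_2$ commute with the maps $\pi$ and $\iota$. They therefore induce morphisms between the sequences $(\ref{two-seq-eqn})$ that are the identity on $B$. By the naturality of connecting morphisms,
$$
\varepsilon(N_1)=\varepsilon(N_3)=\varepsilon(N_2).
$$

It remains to compute $\varepsilon$ for one lift of $B$. Since $\theta$ kills $B$, it acts on $N_0\otimes B$ as $\theta\otimes1$. Hence $N_0\otimes B$ is a lift of $B$. Its sequences $(\ref{two-seq-eqn})$ are those of $N_0$ tensored with $B$, and the lemma follows.
\end{proof}

We write $\omega^k:\OO\to\OO[2k]$ for the $k$-fold composite of shifts of $\omega$. Up to sign, it is equal to $\omega^{\otimes k}$.

\begin{lemma}\label{nonzero-lemma}
In any characteristic, $\omega^k\neq0$ for $k\leq r-1$.
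\end{lemma}

\begin{proof}
For $F\in\CC$, the action of $\VV$ factors through $\QQ$ and gives a map $F\to F\otimes\QQ^\vee$. As the action is commutative, this map extends to the Koszul complex
$$
C(F):=\left(F\to F\otimes\QQ^\vee\to F\otimes\Lambda^2\QQ^\vee\to\cdots\right).
$$
The functor $C$ is exact, so totalization extends it to a triangulated functor from $D^b(\CC)$ to the derived category of sheaves on $U$. In particular, $\omega$ acts on the hypercohomology $\mathbb H^*(U,C(\OO))$ as the composite of the connecting maps of $(\ref{taut-eqn})$ and $(\ref{euler-eqn})$.

If $V$ acts as zero on $F$, then $C(F)$ has zero differential and
$$
\mathbb H^*(U,C(F))=\bigoplus_{i,l}H^i(U,F\otimes\Lambda^l\QQ^\vee).
$$
This applies to $F=\OO$, $\VV$, and $\QQ$. The sequence $(\ref{taut-eqn})$ is split as a sequence of sheaves, and the only non-zero components of the differential of $C(\OO\oplus\QQ)$ are the maps
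$$
\Lambda^l\QQ^\vee\to\QQ\otimes\Lambda^{l+1}\QQ^\vee
$$
given by multiplication by $\id_\QQ\in\QQ\otimes\QQ^\vee$. Up to sign, these maps induce the connecting map of $(\ref{taut-eqn})$. The connecting map of $(\ref{euler-eqn})$ is, up to sign, the cup product with the extension class $\eta\in H^1(U,\QQ^\vee)$ of $(\ref{euler-eqn})$, contracted against the factor $\QQ$. Thus $\omega$ acts by
$$
\pm\,\eta\cup(-):H^i(U,\Lambda^l\QQ^\vee)\to H^{i+1}(U,\Lambda^{l+1}\QQ^\vee),
$$
and $\omega^k$ sends $1\in H^0(U,\OO)$ to $\pm\eta^k$.

Let $P:=\PP(V)$ be the space of lines in $V$. The sequence $(\ref{euler-eqn})$ is the pullback of the Euler sequence along $U\to P$. So $\eta$ is the pullback of the class $h\in H^1(P,\Omega^1_P)$ of that sequence. Up to sign, multiplication by $h$ is the connecting map of
$$
0\to\Omega^l_P\to\Lambda^lV^*\otimes\OO_P(-l)\to\Omega^{l-1}_P\to0 .
$$
The middle term has no cohomology for $1\leq l\leq r-1$, and hence $h^k\neq0$ for $k\leq r-1$. Finally, $U\to P$ is affine, and the direct image of $\OO$ is $\bigoplus_{i\in\ZZ}\OO_P(i)$. Pullback is therefore injective on the cohomology of vector bundles, which gives $\eta^k\neq0$.
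\end{proof}

\subsection{Traces of symmetrizers}
The next result is the key step towards Theorem \ref{main-thm}. Its use of the trace of a symmetrizer follows a standard argument for tensor categories (compare to \cite[Section 7]{Del}).

\begin{prop}\label{trace-prop}
Let $B\in\CC$ have rank $b$, and assume that $B$ has a lift of rank $2b+a$ with $a<r-1$. Then $b(b+1)\cdots(b+a)=0$ in $K$.
\end{prop}

\begin{proof}
The bundle $A$ in $(\ref{two-seq-eqn})$ has rank $a$. Set $k:=a+1$. For $X\in D^b(\CC)$, let $\Sigma_X$ be the endomorphism of $X^{\otimes k}$ given by the sum of all $k!$ permutations of the factors. It is natural in $X$.

By the sign rule, $\Sigma_{A[1]}$ is the shift of the antisymmetrizer $\sum_\sigma\operatorname{sgn}(\sigma)\sigma$ of $A^{\otimes k}$. The antisymmetrizer factors through $\Lambda^kA=0$, and so $\Sigma_{A[1]}=0$. With the notation of $(\ref{epsilon-eqn})$, we get that
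$$
(\delta'\delta)^{\otimes k}\circ\Sigma_B=(\delta')^{\otimes k}\circ\Sigma_{A[1]}\circ\delta^{\otimes k}=0 .
$$
Set $F:=B^{\otimes k}$. By Lemma \ref{lift-lemma}, this equation says that
$$
\omega^{\otimes k}\otimes\Sigma_B:\OO\otimes F\to\OO[2k]\otimes F
$$
is zero. Tensoring with $F^\vee$, and composing with the coevaluation and the evaluation of $F$, we obtain
$$
\tr(\Sigma_B)\,\omega^{\otimes k}=0 .
$$
A permutation with $c$ cycles has trace $b^c$ on $B^{\otimes k}$. Summing over all permutations gives $\tr(\Sigma_B)=b(b+1)\cdots(b+k-1)$. Since $k\leq r-1$, Lemma \ref{nonzero-lemma} shows that this scalar is zero.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{obstruction-thm}(a)}]
Every power of $\theta$ has constant rank on $M\otimes\OO$, and $U$ is reduced. So the images $\mathcal I_i:=\theta^i(M\otimes\OO)$ are subbundles, and they are stable under $V$. Set
$$
N:=\mathcal I_{j-1}/\mathcal I_{j+1}\qquad\text{and}\qquad B:=\mathcal I_j/\mathcal I_{j+1}.
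$$
Then $B\in\CC$. The inclusion $\iota:B\to N$ and the surjection $\pi:N\to B$ induced by $\theta$ make $N$ a lift of $B$. By $(\ref{rank-eqn})$, the ranks of $B$ and $N$ are $b_j$ and $b_{j-1}+b_j=2b_j+a_j$. Now apply Proposition \ref{trace-prop}.
\end{proof}

We can now complete the classification.

\begin{proof}[\textbf{Proof of Theorem \ref{main-thm}}]
$\boxed{(a)\Longrightarrow(b)}$ Let $j\geq1$ with $b_j>0$. The integers $b_j,\ldots,b_j+a_j$ lie between $1$ and $|\ba|$, so they are non-zero in $K$. By Theorem \ref{obstruction-thm}(a), $a_j\geq r-1$.

\smallskip\noindent
$\boxed{(b)\Longrightarrow(c)}$ This is Proposition \ref{realization-prop} with $m=r-1$.

\smallskip\noindent
$\boxed{(c)\Longrightarrow(a)}$ The space $K[x_1,x_2]_{r-1}$ has dimension $r$, so it can be identified with $V$.
\end{proof}

\subsection{A consequence for arbitrary persistence modules}
Let $M$ be any $V$-module. The ranks of all powers of $e\in V$ are maximal on a dense open subset of $V$, on which $e$ has the \emph{generic Jordan type} of $M$. The complement $\Delta(M)$ of this subset is a closed cone.

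\begin{corollary}
Let $\ba$ be a Jordan type with a block of size at least two. Assume that $p=0$ or $|\ba|<p$, and set $\mu:=\min\{a_j\mid b_j>0\}$.
\begin{enumerate}[(a)]
\item If a $V$-module $M$ has generic Jordan type $\ba$, then $\Delta(M)$ has codimension at most $\mu+1$ in $V$.
\item Let $M$ be a persistence module over $\ZZ^d$, $d\geq 2$, with $\jt_{\s_1}(M)=\ba$. Then there is a set of at most $\mu+1$ coordinate directions such that replacing the structure maps in these directions by zero changes the Jordan type.
\end{enumerate}
\end{corollary}

\begin{proof}
$(a)$ We have $0\in\Delta(M)$. Let $c$ be the codimension of $\Delta(M)$; we may assume that $c\geq2$. A general subspace $V'\subseteq V$ of dimension $c$ meets $\Delta(M)$ only at $0$. As a $V'$-module, $M$ has constant Jordan type $\ba$, and Theorem \ref{main-thm} gives $\mu\geq c-1$.

\smallskip\noindent
$(b)$ By Remark \ref{torus-rmk}, the generic Jordan type of $M|_{\s_1}$ is $\ba$, and $\Delta(M|_{\s_1})$ is a union of coordinate subspaces. One of them has codimension at most $\mu+1$ by $(a)$.
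\end{proof}

\section{A lower bound for the number of neighboring blocks}\label{neighbor-sec}

Theorem \ref{obstruction-thm}(a) is an identity in $K$, so for $p>0$ it says nothing once $a_j\geq p-1$. In this section, we prove Theorem \ref{obstruction-thm}(b), which remains effective when $r$ is large compared to $p$. We keep its hypotheses throughout, and we set
$$
s:=a_j\geq1\qquad\text{and}\qquad w:=a_{j-1}+a_{j+1}.
$$

\subsection{An isotropic subspace}
Fix $0\neq e\in V$. We view the elements of $M^*$ as row vectors, and define
$$
Z_i:=\{v\in M\mid e^iv=0\}\qquad\text{and}\qquad Z'_i:=\{\varphi\in M^*\mid\varphi e^i=0\}.
$$
These subspaces are stable under $V$. For $i\geq1$, consider the pairing
$$
Z'_i\times Z_i\to K,\qquad\langle\varphi,v\rangle_i:=\varphi e^{i-1}v .
$$
It has rank $a_i$, its right kernel is $Z_{i-1}+eZ_{i+1}$, and its left kernel is $Z'_{i-1}+Z'_{i+1}e$. Indeed, it suffices to check this on a single Jordan block. If the block has size less than $i$, then $Z_i=Z_{i-1}$. If it has size greater than $i$, then $Z_i=eZ_{i+1}$. In both cases, the pairing is zero. If the block has size $i$, then the pairing has rank one, with right kernel $Z_{i-1}=eZ_{i+1}$. The left kernel is found by duality.

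\begin{lemma}\label{derivative-lemma}
For $i\in\{j-1,j,j+1\}$, we have $\langle\varphi,yv\rangle_i=0$ for all $\varphi\in Z'_i$, $v\in Z_i$, and $y\in V$.
\end{lemma}

\begin{proof}
If $a_i=0$, the pairing is zero. Otherwise, $i\neq0$ in $K$. The kernels of $(e+ty)^i$ form a vector bundle over a neighborhood of $t=0$ in the affine line. Choose a local section $v(t)$ with $v(0)=v$. Differentiating $(e+ty)^iv(t)=0$ at $t=0$ yields
$$
ie^{i-1}yv+e^i\dot v(0)=0 .
$$
Now apply $\varphi$.
\end{proof}

Let $R:=Z_{j-1}+eZ_{j+1}$ and $R':=Z'_{j-1}+Z'_{j+1}e$ be the two kernels of $\langle\,,\rangle_j$. For $\varphi\in Z'_j$ and $v\in Z_j$, define a linear form $\lambda_{e,\varphi,v}\in V^*$ by
\begin{equation}
\lambda_{e,\varphi,v}(y):=\varphi e^{j-2}yv .
\end{equation}
Note that $\lambda_{e,\varphi,v}(e)=\langle\varphi,v\rangle_j$.

\begin{lemma}\label{isotropic-lemma}
Fix $\varphi\in Z'_j$ and $v\in Z_j$. As $(\psi,u)$ ranges over $R'\times R$, the forms $\lambda_{e,\varphi+\psi,v+u}$ lie in an affine subspace of $V^*$ of dimension at most $w$.
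\end{lemma}

\begin{proof}
Consider the pairing $\beta(\psi,u):=\psi e^{j-2}u$ on $R'\times R$. Write $\psi=\psi_-+\psi_+e$ and $u=u_-+eu_+$, with $\psi_\pm\in Z'_{j\pm1}$ and $u_\pm\in Z_{j\pm1}$. Since $\psi_-e^{j-1}=0$ and $e^{j-1}u_-=0$, we have that
\begin{equation}\label{beta-eqn}
\beta(\psi,u)=\langle\psi_-,u_-\rangle_{j-1}+\langle\psi_+,u_+\rangle_{j+1}.
\end{equation}
Thus $\beta$ has rank $w$. It induces a perfect pairing between $w$-dimensional quotients $W'$ of $R'$ and $W$ of $R$.

Let $y\in V$. Lemma \ref{derivative-lemma} for $i=j$ shows that $yv\in R$ and $\varphi y\in R'$. The same lemma for $i=j\pm1$, together with $(\ref{beta-eqn})$, shows that $\beta(\psi,yu)=0$. Therefore
\begin{equation}\label{difference-eqn}
\lambda_{e,\varphi+\psi,v+u}(y)-\lambda_{e,\varphi,v}(y)=\beta(\psi,yv)+\beta(\varphi y,u).
\end{equation}

Let $\kappa:V\to W'\oplus W$ be the linear map that sends $y$ to the class of $(\varphi y,yv)$. The right-hand side of $(\ref{difference-eqn})$ vanishes for $y\in\Ker\kappa$. So all our forms lie in a translate of the annihilator of $\Ker\kappa$, which has dimension $\rk\kappa$. Finally, the elements of $V$ commute, and hence
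$$
\beta(\varphi y,zv)-\beta(\varphi z,yv)=\varphi e^{j-2}(yz-zy)v=0\qquad\text{for all } y,z\in V.
$$
This says that the image of $\kappa$ is isotropic for the standard symplectic form on the $2w$-dimensional space $W'\oplus W$. We conclude that $\rk\kappa\leq w$.
\end{proof}

\subsection{The cohomology of an affine variety}
Fix a prime $\ell\neq p$, and write $H^*(-)$ for \'etale cohomology with coefficients in $\ZZ/\ell$. We use three standard facts about varieties over $K$ (see \cite[Chapter VI, Sections 4, 7, and 11]{Mil}).
\begin{enumerate}[(i)]
\item If $Y$ is affine, then $H^i(Y)=0$ for $i>\dim Y$ (Artin's vanishing theorem).
\item A Zariski locally trivial fibration whose fiber is an affine space induces an isomorphism on $H^*$.
\item If $Y$ is smooth, projective, and connected, then $H^{2\dim Y}(Y)\neq0$.
\end{enumerate}

The idea of comparing a projective bundle with an affine variety is borrowed from the work of Fulton and Lazarsfeld on degeneracy loci and bundle maps of constant rank \cite{FL,Laz}. In our situation, Lemma \ref{isotropic-lemma} supplies an affine variety of the right dimension.

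\begin{proof}[\textbf{Proof of Theorem \ref{obstruction-thm}(b)}]
The subspaces $R\subseteq Z_j$ and $R'\subseteq Z'_j$ depend only on the point $[e]\in P=\PP(V)$. They form vector bundles on $P$, being kernels of bundle maps of constant rank. Let $\FF$ and $\FF'$ be the bundles of rank $s$ with fibers $Z_j/R$ and $Z'_j/R'$. (Up to a twist, $\FF$ is the bundle $\FF_j(M)$ of \cite{BP}.) The pairings $\langle\,,\rangle_j$ give a perfect pairing $\FF'\otimes\FF\to\OO_P(j-1)$. Consider the varieties
\begin{align*}
\widetilde X&:=\left\{([e],[\varphi],[v])\in P\times\PP(M^*)\times\PP(M)\;\middle|\;\varphi e^j=0,\ e^jv=0,\ \varphi e^{j-1}v\neq0\right\},\\
X&:=\left\{([e],[\bar\varphi],[\bar v])\in\PP(\FF')\times_P\PP(\FF)\;\middle|\;\langle\bar\varphi,\bar v\rangle_j\neq0\right\},\\
J&:=\left\{([e],[\lambda])\in P\times\PP(V^*)\;\middle|\;\lambda(e)\neq0\right\}.
\end{align*}
We have $\dim X=(r-1)+2(s-1)$ and $\dim\PP(\FF)=(r-1)+(s-1)$.

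The natural maps $\widetilde X\to X$ and $X\to\PP(\FF)$ are Zariski locally trivial. Their fibers are the affine spaces $R'\times R$ and $\mathbb A^{s-1}$, respectively. By (ii), the map
\begin{equation}\label{iso-eqn}
H^*(\PP(\FF))\to H^*(\widetilde X)
\end{equation}
is an isomorphism.

The variety $J$ is affine, since it is the complement of a hyperplane section of a Segre variety. For the same reason, applied locally on $P$, the morphism $X\to P$ is affine. Thus $X\times_PJ$ is affine over $J$, and so it is an affine variety. Since $\lambda_{e,\varphi,v}(e)\neq0$ on $\widetilde X$, we have a morphism
$$
\widetilde X\to X\times_PJ,\qquad([e],[\varphi],[v])\mapsto\left([e],[\bar\varphi],[\bar v],[\lambda_{e,\varphi,v}]\right).
$$
Its image is constructible, and by Lemma \ref{isotropic-lemma}, the fibers of this image over $X$ have dimension at most $w$. The closure $Y$ of the image is therefore an affine variety with
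$$
\dim Y\leq(r-1)+2(s-1)+w .
$$

The isomorphism $(\ref{iso-eqn})$ factors through $H^*(Y)$. By (iii), $H^{2(r-1)+2(s-1)}(Y)\neq0$. Now (i) gives
$$
2(r-1)+2(s-1)\leq(r-1)+2(s-1)+w,
$$
that is, $w\geq r-1$.
\end{proof}

\begin{rmk}
The inequality is sharp for every $j\geq 2$, $r\geq 2$, and $s\geq 1$. Indeed, by Proposition \ref{realization-prop}, the type $[j]^s[j-1]^{r-1}\cdots[1]^{r-1}$ occurs in every characteristic.
\end{rmk}

\section{Stable Jordan types for elementary abelian $p$-groups}\label{stable-sec}

In this section, $p>0$ and $E$ has rank $r$. A $V$-module of constant Jordan type $\ba\in\NN^{p-1}$ is killed by $e^p$ for all $e\in V$, so it is a $KE$-module. By Proposition \ref{realization-prop} and Lemma \ref{heller-lemma}, every sum
\begin{equation}\label{standard-eqn}
\ba'+\rev(\ba''),\qquad\text{with }\ba',\ba''\in\NN^{p-1}\text{ both $(r-1)$-admissible},
\end{equation}
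is a stable constant Jordan type, whatever its number of blocks. We are now able to prove the two remaining theorems.

\begin{proof}[\textbf{Proof of Theorem \ref{stable-thm}}]
Let $M$ be a $KE$-module of constant Jordan type $(a_1,\ldots,a_p)$, with stable type $\ba=(a_1,\ldots,a_{p-1})$. We must show that $\ba$ has the form $(\ref{standard-eqn})$.

\smallskip
\textbf{Case 1:} Suppose that $|\ba|<p$. Set $b_j=a_{j+1}+\cdots+a_p$, and consider the real intervals $L_j:=[b_j,b_{j-1}]$ of length $a_j$, for $1\leq j\leq p-1$. They subdivide the interval $[b_{p-1},b_0]$, which has length $|\ba|$ and thus contains at most one multiple of $p$. By Theorem \ref{obstruction-thm}(a), we have $a_j\geq r-1$ unless $L_j$ contains a multiple of $p$.

If $[b_{p-1},b_0]$ contains no multiple of $p$, then $\ba$ itself is $(r-1)$-admissible. Otherwise, let $c$ be this multiple. Let $a'_j$ be the length of the part of $L_j$ to the right of $c$, and let $a''_{p-j}$ be the length of the part to the left. Then $\ba=\ba'+\rev(\ba'')$.

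If $a'_i\neq0$ for some $i>j$, then $b_j\geq b_{i-1}>c$. So $L_j$ lies strictly to the right of $c$, and $a'_j=a_j\geq r-1$. Similarly, if $a''_{p-i}\neq0$ for some $i<j$, then $b_{j-1}\leq b_i<c$, and $a''_{p-j}=a_j\geq r-1$. Thus $\ba'$ and $\ba''$ are $(r-1)$-admissible.

\smallskip
\textbf{Case 2:} Suppose that $|\ba|<2r-2$. For $p\leq3$, every element of $\NN^{p-1}$ has the form $(\ref{standard-eqn})$, so we assume that $p\geq5$. Let
$$
G:=\{j\mid 2\leq j\leq p-2,\ a_j\neq0\}.
$$
By Theorem \ref{obstruction-thm}(b), we have $a_{j-1}+a_{j+1}\geq r-1$ for all $j\in G$. If $G$ contained an even and an odd integer, there would be at least $r-1$ blocks of each parity in $\ba$, which is impossible. In particular, $G$ contains no two consecutive integers. It follows that for each $j\in G$, either $j=2$ and $a_1\geq r-1$, or $j=p-2$ and $a_{p-1}\geq r-1$. We may therefore take
$$
\ba'=(a_1,a_2,0,\ldots,0)\qquad\text{and}\qquad\ba''=(a_{p-1},a_{p-2},0,\ldots,0).
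$$
This completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{cfp-thm}}]
If $j\geq r-1$, then $[2]^s[1]^j$ is $(r-1)$-admissible, and so it occurs. Conversely, let $M$ have this stable type. Since $p\geq5$, the module $M$ has no blocks of size $3$, and Theorem \ref{obstruction-thm}(b) applies to its blocks of size $2$. It gives $j=a_1+a_3\geq r-1$.
\end{proof}

\begin{rmk}\label{sharp-rmk}
Let $r=2$ and $p\geq5$, and let $\mathfrak m$ be the radical of $KE$. By \cite[Section 2]{CFP}, the module $\mathfrak m^{p-2}/\mathfrak m^{p+1}$ has constant Jordan type $[3]^{p-2}[2]^2$. This type has exactly $p$ blocks, and none of them has size $1$ or $p-1$. So it is neither $1$-admissible nor of the form $(\ref{standard-eqn})$. Hence the bounds on $|\ba|$ in Theorems \ref{main-thm} and \ref{stable-thm} are optimal for $r=2$ and $p\geq 5$. We do not know the optimal bounds for $r\geq3$.
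\end{rmk}

\end{document}
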